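# Shub's periodic point conjecture holds on the two-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $f\colon S^2\to S^2$ is a $C^1$ map of degree $d$ with $|d|\ge 2$, then $f^n$ has at least $(\frac1{16}-o(1))|d|^n$ distinct fixed points. This proves Shub's growth rate conjecture for the two-sphere and answers the 1974 question of Shub and Sullivan for all closed surfaces. We also treat topological branched coverings, with no assumption of smoothness, expansion or postcritical finiteness. If such a map has no totally invariant periodic orbit, then $f^n$ has at least $(1-o(1))d^n$ fixed points. The first proof uses knot signatures, and the second uses a quasimorphism on the braid group.

## 1. Introduction

For a map $f$, let $N_n(f)\le\infty$ be the number of distinct fixed points of $f^n$. If $f\colon S^2\to S^2$ has degree $d$ with $|d|\ge2$, the Lefschetz number is $L(f^n)=1+d^n$. One therefore hopes for the *growth rate inequality*
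$$\limsup_{n\to\infty}\frac1n\log N_n(f)\ \ge\ \log|d|. \tag{1}$$
The difficulty is that a single fixed point can have arbitrarily large index. For example, the continuous map $z\mapsto 2z^2/|z|$ has degree 2 and only two periodic points [SS].

In this paper, branched coverings preserve orientation, and $\deg_f(p)$ is the local degree. A *Thurston map* is a branched covering of $S^2$ of degree at least 2 whose postcritical set $\operatorname{post}f$ is finite. Li [Li, Theorem 1.1] proved that an *expanding* Thurston map has exactly $1+d$ fixed points, counted with local degree. He used tilings, and remarked that it is not clear how to argue from the Lefschetz formula. We address the general problem behind that remark: when does the Lefschetz number count actual periodic points?

### Previous results

**Smooth maps.** Shub [Sh1, Problem 4] and Shub–Sullivan [SS] asked whether, for a $C^1$ self-map of a closed manifold, the exponential growth rate of $N_n(f)$ is at least that of $|L(f^n)|$. On $S^2$ this is (1). That case was singled out in [Sh2, PS] and is known as Shub's conjecture.

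For general $C^1$ maps of $S^2$ with $|d|\ge 2$, it was known that there are infinitely many periodic points [SS], and that the number with period at most $n$ grows at least linearly [BB]. Inequality (1) was known under additional hypotheses:

- $f$ preserves a singular foliation. This was proved for particular foliations in [PS, Mi, GMN], and in general in November 2026 [HMS].
- $f$ has two attracting fixed points and satisfies a homotopical condition on their complement [H+].
- All periodic orbits are isolated as invariant sets [HR].

**Branched coverings.** Besides rational maps and expanding Thurston maps, (1) was known, with explicit exceptions, for Thurston maps with parabolic orbifold [IPRX2]. It was also known, again with exceptions, for coverings that have a completely invariant simply connected region with locally connected boundary [IPRX1]. The case of general Thurston maps was open. See the survey [Xa] for these and related special cases.

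### New results

**Theorem A.** *Let $f\colon S^2\to S^2$ be a $C^1$ map of degree $d$ with $|d|\ge2$. Then*

*(a) $\displaystyle\liminf_{n\to\infty} N_n(f)/|d|^n\ge \tfrac1{16}$;*

*(b) $N_{2n}(f)\ge \frac1{49}(|d|^n+1)^2$ for every $n\ge1$.*

*In particular, (1) holds, even with $\liminf$ in place of $\limsup$.*

The bound in (b) depends only on the degree. There is no such bound for $N_1$, since $z+z^{1-d}$ has a single fixed point. There is also no exponential bound depending only on the homotopy class on simply connected manifolds of dimension at least 3 [GJ].

**Corollary B.** *For every $C^1$ self-map $f$ of a closed connected surface there is $c>0$ such that $N_n(f)\ge c\,|L(f^n)|$ for all $n$.*

For a branched covering $F$, let $V(F)$ denote the set of critical values.

**Theorem C.** *Every branched covering $F\colon S^2\to S^2$ of degree $D\ge2$ satisfies*
$$\sum_{F(p)=p}\deg_F(p)\ \ge\ D+1-\#V(F).$$

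Equality holds for $z+1/z$. For rational maps the inequality follows from Fatou's theorem that parabolic basins contain critical values. Theorem C shows that this count is purely topological.

**Corollary D.** *Let $f\colon S^2\to S^2$ be a branched covering of degree $d\ge 2$.*

*(a) If $f$ is a Thurston map, then $\sum_{f^n(p)=p}\deg_{f^n}(p)\ge d^n+1-\#\operatorname{post}f$ for all $n$.*

*(b) If $f$ has no totally invariant periodic orbit, then $\liminf_n N_n(f)/d^n\ge1$.*

*(c) Inequality (1) holds unless there is a point $p$ with $f^{-1}(p)=\{p\}$.*

Part (a) extends the lower bound in Li's formula to all Thurston maps, up to an additive constant. The map $2z^2/|z|$ shows that the exception in (c) is needed. We do not claim that the constants in Theorem A are optimal, and we do not address the Shub–Sullivan question in higher dimensions.

### The idea

We do not intersect the graph of $f^n$ with the diagonal. Instead we write $f^n=G\circ F$ and intersect the graph of $F$ with the transposed graph of $G$. These are two embedded spheres in $S^2\times S^2$. Because they are $C^1$, the link of each isolated intersection point is a closed 2-braid, however degenerate the point is.

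The signature function of a closed 2-braid is linear on $(0,\frac12]$ up to a bounded error. A theorem of Viro and Gilmer forces the sum of these functions to be close to a *quadratic* function with leading coefficient of order $|d|^n$. All the errors are bounded by a constant times the number of intersection points, so that number must be at least of order $|d|^n$.

The use of signatures of branched covers to constrain surfaces in 4-manifolds goes back to Rokhlin [Ro], and is classical in the study of singular algebraic curves. The proof of Theorem C is independent of that of Theorem A and is in the spirit of the Milnor–Wood inequality.

## 2. Configurations of spheres in $S^2\times S^2$

Let $X=S^2\times S^2$. For a knot $K$ with Seifert matrix $A$ and for $0<t<1$, let $\sigma_K(t)$ be the Levine–Tristram signature, that is, the signature of
$$(1-e^{2\pi it})A+(1-e^{-2\pi it})A^{T}.$$
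It is additive under connected sum, does not depend on the orientation of $K$, and changes sign under mirroring.

We use the following theorem of Viro [Vi] and Gilmer [Gi, Theorem 4.1]. It is [MMP, Theorem 3.6] for the manifold $X$, which has $H_1=0$, signature $0$ and $b_2=2$.

**Theorem 2.1 (Viro, Gilmer).** *Let $B\subset X$ be a smooth closed 4-ball. Let $\Sigma\subset X\setminus\operatorname{int}B$ be a smooth, compact, connected, oriented, properly embedded surface of genus $g$ whose boundary is a knot $K\subset\partial B$. Suppose that its class $\xi\in H_2(X,B;\mathbb Z)=H_2(X;\mathbb Z)$ is divisible by a prime power $q$. Then*
$$\bigl|\sigma_K(t)-2t(1-t)\,\xi^2\bigr|\le 2+2g\qquad\text{for } t=\tfrac1q,\tfrac2q,\dots,\tfrac{q-1}q .$$

For $l\in\mathbb Z$, let $T(2,l)$ be the closure of the 2-braid with $l$ half twists. It is a knot when $l$ is odd, and the unknot when $l=\pm1$.

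**Lemma 2.2.** *If $K=T(2,l)$ with $l$ odd, and $0<s\le\frac14$, then $|\sigma_K(2s)-2\sigma_K(s)|\le2$.*

*Proof.* We may assume $l\ge3$. Take the Seifert matrix of size $l-1$ with $-1$ on the diagonal and $1$ just above it. The associated Hermitian matrix is tridiagonal, with diagonal entries $-4\sin^2\pi t$ and off-diagonal entries of modulus $2\sin\pi t$. Its eigenvalues are
$$4\sin(\pi t)\Bigl(\sin\frac{\pi\nu}{l}-\sin\pi t\Bigr),\qquad \nu\in\mathbb Z+\tfrac12,\quad |\nu|<\tfrac l2 .$$

Let $0<t\le\frac12$. For $\nu>0$, the pair $\pm\nu$ contributes $-2$, $-1$ or $0$ to the signature according as $\nu<lt$, $\nu=lt$ or $\nu>lt$. Hence $|\sigma_K(t)+2lt|\le1$, with strict inequality if $t<\frac12$. The integer $\sigma_K(2s)-2\sigma_K(s)$ therefore has modulus less than 3. ∎

Put $s_q=\lfloor q/4\rfloor/q$. Then $s_q\ge\frac17$ for $q\ge4$, and $s_q\to\frac14$ as $q\to\infty$.

**Proposition 2.3.** *Let $C_1,\dots,C_r\subset X$, with $r\ge2$, be oriented $C^1$ embedded 2-spheres with connected union. Suppose that exactly $M<\infty$ points lie on two of the spheres, and no point lies on three. If $\xi=\sum_i[C_i]$ is divisible by a prime power $q\ge4$, then*
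$$M\ \ge\ \tfrac12\,s_q^2\,|\xi^2| .$$

No transversality is assumed.

*Proof.* **Step 1: the local links are closed 2-braids.** Let $p$ lie on two of the spheres. Choose a 2-plane in $T_pX$ complementary to both tangent planes. Choose smooth coordinates $(z,w)\in\mathbb R^2\times\mathbb R^2$ centered at $p$ in which this plane is $\{z=0\}$. Near $p$, the two spheres are then graphs $w=u_1(z)$ and $w=u_2(z)$ of $C^1$ functions that agree only at $z=0$.

Take a small bidisc $B_p=\{|z|\le\rho,\ |w|\le\rho'\}$ with $\rho\ll\rho'$. It meets $\bigcup C_i$ exactly in these two graphs over $|z|\le\rho$, and $|w|<\rho'$ on both graphs. Choose the $B_p$ pairwise disjoint and round their corners, so that they are smooth balls.

Now replace the spheres by sufficiently $C^1$-close smooth embedded spheres. By compactness they are still disjoint outside the interiors of the $B_p$, and they still meet each $B_p$ in two graphs of the above form. They therefore meet $\partial B_p$ in two disjoint graphs over the circle $|z|=\rho$. This link $L_p$ is a closed pure 2-braid. As an unoriented link it is $T(2,2k)$ for some $k\in\mathbb Z$. Its two strands may be oriented in the same direction or in opposite directions.

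**Step 2: from links to knots.** One orientation-compatible band move turns $L_p$ into a knot $K_p=T(2,l_p)$:

- If the strands have the same direction, attach a half-twisted band between them. This adds one crossing and gives $T(2,2k+1)$.
- If they have opposite directions, attach a flat band between them. All crossings can then be untwisted, and we get the unknot.

Let $B_p'\subset\operatorname{int}B_p$ be a smaller concentric ball. Delete the two discs in $B_p$, and insert the trace of the band move, a pair of pants, in the collar $B_p\setminus\operatorname{int}B'_p$. Doing this for every $p$ gives a connected oriented smooth surface $\Sigma'$, properly embedded in $X\setminus\bigcup\operatorname{int}B_p'$.

This surface has $M$ boundary components and Euler characteristic $2r-3M$. Its genus is therefore
$$g=M-r+1\le M-1 .$$
Coning off its boundary components inside the $B'_p$ gives a cycle that agrees with $\sum C_i$ outside the disjoint balls $B_p$. This cycle represents $\xi$.

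Choose $M-1$ disjoint proper arcs in $\Sigma'$ that join its boundary components in the pattern of a tree. The union of the balls $B_p'$ with thin tubular neighborhoods of these arcs in $X$ is, after rounding corners, a 4-ball $B$. The surface $\Sigma=\Sigma'\setminus\operatorname{int}B$ is connected, has genus $g$ and represents $\xi$. Its boundary is the connected sum $K$ of the knots $K_p$.

**Step 3: comparing two signatures.** Put $s=s_q$ and $e(t)=\sigma_K(t)-2t(1-t)\xi^2$. By Theorem 2.1, both $|e(s)|$ and $|e(2s)|$ are at most $2+2g\le 2M$. Moreover,
$$e(2s)-2e(s)=4s^2\xi^2+\sum_p\bigl(\sigma_{K_p}(2s)-2\sigma_{K_p}(s)\bigr).$$
The left side has modulus at most $6M$. By Lemma 2.2, the sum has modulus at most $2M$. Hence $4s^2|\xi^2|\le8M$. ∎

## 3. Proofs of Theorem A and Corollary B

Let $e_1=[S^2\times\mathrm{pt}]$ and $e_2=[\mathrm{pt}\times S^2]$, so that $e_1^2=e_2^2=0$ and $e_1\cdot e_2=1$. For $C^1$ maps $F,G\colon S^2\to S^2$, set
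$$\Gamma_F=\{(x,F(x)):x\in S^2\},\qquad \Gamma'_G=\{(G(y),y):y\in S^2\}.$$
These are $C^1$ embedded spheres, whatever critical points $F$ and $G$ have. Their classes are
$$[\Gamma_F]=e_1+(\deg F)\,e_2,\qquad[\Gamma'_G]=(\deg G)\,e_1+e_2 .$$
Projection to the first factor is a bijection from $\Gamma_F\cap\Gamma'_G$ onto $\operatorname{Fix}(G\circ F)$. If $G\circ F=f^n$, this set is nonempty, because $L(f^n)=1+d^n\neq0$.

**Proof of Theorem A(a).** For $k\ge 2$, let $q_k$ be the largest prime power dividing $d^k+1$. An integer whose prime power divisors are all at most $Q$ divides $Q!$. Hence $q_k\to\infty$.

Fix $k$ with $q=q_k\ge4$, and put $G=f^k$. Sard's theorem holds for $C^1$ maps between surfaces, so $G$ has a regular value. By the inverse function theorem and compactness, there are a nonempty open set $U$ and an integer $\nu$ such that $\#G^{-1}(x)=\nu$ for all $x\in U$.

Let $n>k$. We may assume $N_n(f)<\infty$. Put $F=f^{n-k}$, and choose $j\in\{0,\dots,q-1\}$ such that $q$ divides $d^{n-k}+1+j$. Choose distinct points $x_1,\dots,x_j\in U\setminus\operatorname{Fix}(f^n)$, and consider the spheres
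$$\Gamma_F,\quad\Gamma'_G,\quad\{x_1\}\times S^2,\ \dots,\ \{x_j\}\times S^2 .$$

Each vertical sphere meets $\Gamma_F$ once, meets $\Gamma'_G$ in $\nu$ points, and misses $\Gamma_F\cap\Gamma_G'$. So the union is connected, has no triple points, and has $N_n(f)+j(1+\nu)$ double points. Its class
$$\xi=(d^k+1)\,e_1+(d^{n-k}+1+j)\,e_2$$
is divisible by $q$. Proposition 2.3 gives
$$N_n(f)\ \ge\ s_q^2\,|d^k+1|\,|d^{n-k}+1+j|-q(1+\nu).$$
Here $q$ and $\nu$ do not depend on $n$, and $0\le j<q$. Therefore
$$\liminf_{n\to\infty}\frac{N_n(f)}{|d|^n}\ \ge\ s_{q_k}^2\,\frac{|d^k+1|}{|d|^k}.$$
As $k\to\infty$, the right side tends to $\frac1{16}$. ∎

**Proof of Theorem A(b).** Assume $N_{2n}(f)<\infty$, and put $P=|d|^n+1$. If $P\le6$, the claim follows from $N_{2n}(f)\ge1$. Otherwise $P$ has a prime power divisor $q\ge4$.

Take $F=G=f^n$, and let $\varepsilon$ be the sign of $d^n$. Reverse the orientation of $\Gamma'_G$ if $\varepsilon=-1$. The two spheres then have total class $\xi=P(e_1+\varepsilon e_2)$, so $|\xi^2|=2P^2$. Proposition 2.3 gives $N_{2n}(f)\ge s_q^2P^2\ge P^2/49$. ∎

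**Proof of Corollary B.** We have $N_n(f)\ge1$ whenever $L(f^n)\ne0$. So only those $n$ for which $|L(f^n)|$ is large matter. The Lefschetz numbers are bounded on $\mathbb{RP}^2$, and on $S^2$ when $|d|\le1$. The remaining maps of $S^2$ are covered by Theorem A.

The other surfaces are covered by known results on the Nielsen number $\mathcal N(g)$, which is a lower bound for $\#\operatorname{Fix}(g)$. On the torus and the Klein bottle, $\mathcal N(g)\ge|L(g)|$ for every self-map $g$ [Mc]. On a surface of Euler characteristic $\chi<0$, every self-map satisfies $|L(g)-\chi|\le \mathcal N(g)-\chi$ [Ji]. Apply these inequalities to $g=f^n$. ∎

## 4. Fixed critical points of branched coverings

Without smoothness, a fixed critical point need not be attracting. The following lemma gives the control we need at such a point.

Let $Y=\mathbb C\setminus\{0,1\}$, with base point $\frac12$. Let $a,b\in\pi_1(Y)$ be the standard counterclockwise loops around $0$ and $1$.

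**Lemma 4.1.** *Let $h$ be an orientation-preserving homeomorphism between neighborhoods of $0$ in $\mathbb C$, with $h(0)=0$. Let $F(x)=h(x)^m$ with $m\ge2$, and suppose that $0$ is an isolated fixed point of $F$. As $x$ traverses a small circle about $0$ counterclockwise, the loop $F(x)/x$ is freely homotopic in $Y$ to*
$$\Bigl(\prod_{j=1}^{m-1}a^jb^{k_j}a^{-j}\Bigr)\,a^{m-1} \tag{2}$$
*for some integers $k_j$. The fixed point index of $F$ at $0$ is $1+\sum_j k_j$.*

*Proof.* The last assertion follows from the first, since $x-F(x)=x\,(1-F(x)/x)$.

**Step 1: general position.** A homeomorphism between surfaces can be approximated by diffeomorphisms in the fine $C^0$ topology [Mu, §6]. Apply this to $h$ on a punctured neighborhood of $0$, and then apply transversality in the fine $C^\infty$ topology. Sufficiently close approximations preserve the hypotheses and the homotopy class of our loop.

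We may thus assume that $h$ is smooth off $0$ and that $0$ is a regular value of $\log|F(x)/x|$. By Sard's theorem we may take our small circle transverse to the curves $|F(x)|=|x|$.

Write $x=e^{2\pi iz}$. The punctured disc bounded by the circle lifts to a half-plane $H=\{\operatorname{Im}z\ge c\}$. Multiplying a lift of $h$ by $m$ gives a lift $\Phi\colon H\to\mathbb C$ of $F$. It is an embedding, it satisfies $\Phi(z+1)=\Phi(z)+m$, and its image contains all points of large imaginary part. The function $\eta(z)=\Phi(z)-z$ omits $\mathbb Z$ and satisfies
$$\eta(z+1)=\eta(z)+m-1,\qquad e^{2\pi i\eta(z)}=F(x)/x .$$

Let $E=\{z\in H:\eta(z)\in\mathbb R\}$. Then $E/\mathbb Z$ is a properly embedded 1-manifold in the half-cylinder $H/\mathbb Z$, with finitely many boundary points. On each component of $E$, the function $\eta$ takes values in one interval $(j,j+1)$ with $j\in\mathbb Z$. Call $j$ the *label* of the component. A component that meets $\partial H$ is either a compact arc with both ends on $\partial H$, or a *ray* along which $\operatorname{Im}z\to\infty$. Order the rays from left to right by their endpoints.

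**Step 2: if $\alpha<\alpha'$ are rays with labels $j$ and $j'$, then $j'\ge j-1$.** Translating a ray by $1$ raises its label by $m-1$. So we may assume $\alpha<\alpha'\le\alpha+1$.

Fix a large height $t$. For a set $S$, let $\ell(S)$ be the least real part of a point of $S$ at height $t$. This minimum exists for the rays and for their images under $\Phi$, since $\Phi$ preserves heights on $E$.

A ray separates $H$ and meets each horizontal strip in a compact set. So a path that comes from the far left within a horizontal strip must meet a given ray before it meets any ray to the right of that one. Applying this to the line $\operatorname{Im}z=t$ gives
$$\ell(\alpha')\le\ell(\alpha+1)=\ell(\alpha)+1 .$$
The preimage of this line under $\Phi$ is also such a path, because $\Phi^{-1}(z+m)=\Phi^{-1}(z)+1$. Hence $\ell(\Phi\alpha)<\ell(\Phi\alpha')$.

Finally, $\Phi$ moves each point of $\alpha$ horizontally by an amount in $(j,j+1)$, and each point of $\alpha'$ by an amount in $(j',j'+1)$. Therefore
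$$\ell(\alpha)+j<\ell(\Phi\alpha)<\ell(\Phi\alpha')<\ell(\alpha')+j'+1\le\ell(\alpha)+j'+2 .$$
This gives $j'>j-2$, as claimed.

**Step 3: reading off the word.** The path $\eta|_{\partial H}$ crosses the real axis exactly at the points of $E\cap\partial H$. The two ends of an innermost compact arc of $E$ give consecutive crossings of the same interval $(j,j+1)$. They can be cancelled by a homotopy in $\mathbb C\setminus\mathbb Z$ that respects the periodicity. Repeating this, we are left with only the crossings that come from rays.

If no crossings are left, the loop $F(x)/x$ is homotopic to $a^{m-1}$ or $(ab)^{m-1}$. Both have the form (2).

Otherwise, decompose the path into its excursions from the upper half-plane to the lower half-plane and back. Let $b_j$ be the counterclockwise loop around the integer $j$, based in the upper half-plane. It projects to $a^jba^{-j}$. Consider an excursion that goes down through $(j,j+1)$ and up through $(j',j'+1)$. By Step 2 there are two possibilities:

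- $j'\ge j$, and the excursion represents $b_{j+1}\cdots b_{j'}$;
- $j'=j-1$, and it represents $b_j^{-1}$.

In both cases its indices run from $\min(j,j')+1$ to $\max(j,j')$. By Step 2, every later label is at least $\max(j,j')-1$. So every index in a later excursion is at least $\max(j,j')$.

The whole path therefore spells a bi-infinite word $\cdots b_0^{k_0}b_1^{k_1}b_2^{k_2}\cdots$ with nondecreasing indices. One period shifts the indices by $m-1\ge1$. Hence each $k_j$ is finite, and the letters with indices $1,\dots,m-1$ form one period. Projecting to $Y$ gives (2), up to conjugacy. ∎

## 5. Proofs of Theorem C and Corollary D

If $D=2$, then $\#V(F)=2$, and Theorem C follows from the Lefschetz theorem. So assume that $D\ge3$ and that $\operatorname{Fix}F$ is finite. Write $V=V(F)$ and $m_p=\deg_F(p)$, and let $i(p)$ be the fixed point index. Identify $S^2$ with $\mathbb C\cup\{\infty\}$ so that $\infty\notin V\cup\operatorname{Fix}F$.

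### The twist coefficient

A loop of $D$-point subsets of $\mathbb C$ determines a conjugacy class in the braid group $B_D$. Let $\Delta^2$ be the counterclockwise full twist, which is central. The *fractional Dehn twist coefficient* $\omega\colon B_D\to\mathbb R$ is a conjugacy-invariant function with the following properties ([Ma]; see also [Fe]):
$$|\omega(\beta\beta')-\omega(\beta)-\omega(\beta')|\le1,\qquad\omega(\beta^k)=k\,\omega(\beta),$$
$$\omega(\Delta^2\beta)=\omega(\beta)+1,\qquad\omega|_{B_{D-1}}=0 .$$
We use two consequences.

**(S)** *If a loop of configurations avoids a fixed straight line and has points on both sides of it, then $\omega=0$.*

Such a braid is a product of two commuting braids, each conjugate into $B_{D-1}$. The first two properties imply that $\omega$ is additive on commuting elements.

**(R)** *Suppose that one point of the configuration traces a closed loop and always has maximal modulus in the configuration. Then $\omega$ equals its winding number $k$ about $0$.*

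Dividing the configuration by this point multiplies the braid by $\Delta^{-2k}$. The point then stays at $1$, and all the others stay strictly to its left, so (S) applies.

### The braid of preimages

Let $\Omega=\{(x,y)\in\mathbb C^2: x\notin V,\ F(y)\ne x\}$. For $(x,y)\in\Omega$, put
$$Q(x,y)=\Bigl\{\frac1{z-y}: z\in F^{-1}(x)\Bigr\},\qquad\text{where } \tfrac1\infty=0 .$$
This is a $D$-point subset of $\mathbb C$ that depends continuously on $(x,y)$. For a loop $\gamma$ in $\Omega$, set $\tau(\gamma)=-\omega(Q\circ\gamma)$.

For $v\in V\cup\operatorname{Fix}F$, let $x$ traverse a small counterclockwise circle about $v$. This gives two loops in $\Omega$,
$$\gamma_v=(x,x),\qquad\lambda_v=(x,v).$$
Define $\gamma_\infty=(x,x)$ in the same way, using a large counterclockwise circle.

Near a point $c\in F^{-1}(v)$ we can write $F(z)=v+h(z)^{m_c}$, where $h$ is an orientation-preserving homeomorphism onto a round disc and $h(c)=0$. We also recall that an orientation-preserving embedding of a closed disc in $\mathbb C$ is isotopic to the inclusion. If the embedding fixes $0$, the isotopy can be chosen to fix $0$.

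**Lemma 5.1.**

*(i) The braid of $\gamma_\infty$ is $\Delta^{-4}$.*

*(ii) Let $v\in V\setminus\operatorname{Fix}F$. Then $\tau(\gamma_v)=-1/D$ if $F^{-1}(v)$ is a single point, and $\tau(\gamma_v)=0$ otherwise.*

*(iii) Let $p\in\operatorname{Fix}F$. Then $\gamma_p$ is freely homotopic in $\Omega$ to a product of $m_p$ loops whose values of $\tau$ add up to $i(p)-1+1/m_p$.*

*Proof.* (i) For $x$ near $\infty$, the preimages $z_1(x),\dots,z_D(x)$ are continuous. They tend to distinct finite limits as $x\to\infty$. Moreover,
$$-x^2\Bigl(\frac1{z_j(x)-x}+\frac1x\Bigr)=\frac{x\,z_j(x)}{x-z_j(x)}\longrightarrow z_j(\infty).$$
So the braid becomes trivial after a translation followed by multiplication by $-x^2$. The translation does not change the braid, and the multiplication multiplies it by $\Delta^4$.

(ii) Since $F(v)\ne v$, moving $y$ radially to $v$ is a homotopy in $\Omega$ from $\gamma_v$ to $\lambda_v$. Along $\lambda_v$, the configuration stays in small clusters around the points $1/(c-v)$ with $c\in F^{-1}(v)$. If there are at least two clusters, (S) applies.

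If there is only one cluster, the configuration is the image of $\{u:u^D=x-v\}$ under a fixed orientation-preserving embedding of a disc. Isotope this embedding to the inclusion and traverse the loop $D$ times. Then (R) gives $D\omega=1$.

(iii) Translate so that $p=0$, and put $m=m_p$.

*The case $m=1$.* Let $z(x)$ be the local inverse of $F$ that fixes $0$. Along $\gamma_p$, the point $1/(z(x)-x)$ has maximal modulus. We have $z(x)-x=z(x)-F(z(x))$, and $z(x)$ goes once counterclockwise around $0$. So $z(x)-x$ has winding number $i(p)$, and (R) gives $\tau(\gamma_p)=i(p)$.

*The case $m\ge2$.* Write $F(y)=h(y)^m$, where $h\colon U\to\{|u|<\epsilon\}$ and $\epsilon$ is small. The loop $\gamma_p$ lies in
$$\Omega_p=\{(x,y):0<|x|<\epsilon^m,\ y\in U\setminus\{0\},\ F(y)\neq x\}\subset\Omega .$$
The coordinates $u=h(y)$ and $\zeta=F(y)/x$ identify $\Omega_p$ with
$$\{(u,\zeta):\zeta\in Y,\ 0<|u|<\epsilon\min(1,|\zeta|^{1/m})\}.$$
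Hence $\pi_1(\Omega_p)=\mathbb Z\times\pi_1(Y)$, where the first factor records the winding number of $u$. By Lemma 4.1, $\gamma_p$ is conjugate to
$$\prod_{j=1}^{m-1}\bigl(0,\,a^jb^{k_j}a^{-j}\bigr)\cdot\bigl(1,\,a^{m-1}\bigr),\qquad\text{with }\sum_jk_j=i(p)-1 .$$

The class $(0,b)$ is represented by keeping $x$ fixed while $y$ makes a small counterclockwise loop around a point $z\in U\cap F^{-1}(x)$. Applying (R) to $1/(z-y)$ gives $\tau=1$. So the $j$-th factor above has $\tau=k_j$.

The class $(1,a^{m-1})$ is represented by $x=re^{i\theta}$, $u=r'e^{i\theta}$, with $r$ small and $(r')^m<r$. Letting $r'\to0$ gives a homotopy in $\Omega$ to $\lambda_p$. Along $\lambda_p$, the $m$ preimages of $x$ near $0$ are the points $h^{-1}(u)$ with $u^m=x$.

Isotope $h^{-1}$ to the inclusion, fixing $0$. If $r$ is small, these $m$ points stay closer to $0$ than all other preimages throughout the isotopy. We may therefore replace them by the roots $u$ themselves. Traversing the loop $m$ times and applying (R) to $1/u$ gives $m\omega=-1$. So the last factor has $\tau=1/m$. ∎

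**Proof of Theorem C.** Put
$$W=\sum_{p\in\operatorname{Fix}F}m_p,\qquad R=W+\#(V\setminus\operatorname{Fix}F).$$
By the Riemann–Hurwitz formula, $\#V\ge2$, so $R\ge2$. The same formula shows that at most two points have a single preimage.

In $\mathbb C\setminus(V\cup\operatorname{Fix}F)$, a large circle is a product of conjugates of the small circles about the punctures, each used once. Map this relation into $\Omega$ by $x\mapsto(x,x)$ and apply Lemma 5.1. We obtain a factorization
$$\Delta^{-4}=\beta_1\cdots\beta_R$$
in $B_D$. Every fixed critical point lies in $V$, and $\sum_p i(p)=D+1$ by the Lefschetz formula. Hence
$$-\sum_{j=1}^R\omega(\beta_j)\ \ge\ \sum_{p\in\operatorname{Fix}F}\Bigl(i(p)-1+\frac1{m_p}\Bigr)-\frac2D\ \ge\ D+1-\#(V\cap\operatorname{Fix}F)-\frac2D. \tag{3}$$

On the other hand, $\beta_1\cdots\beta_{R-1}=\Delta^{-4}\beta_R^{-1}$, so $\omega(\beta_1\cdots\beta_{R-1})=-2-\omega(\beta_R)$. This number differs from $\sum_{j<R}\omega(\beta_j)$ by at most $R-2$. Therefore
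$$-\sum_{j=1}^R\omega(\beta_j)\ \le\ R. \tag{4}$$
Together, (3) and (4) give $W\ge D+1-\#V-2/D$. Since $W$ is an integer and $D\ge3$, the theorem follows. ∎

**Proof of Corollary D.** The critical values of $f^n$ are the points $f^j(c)$, where $c$ is a critical point of $f$ and $1\le j\le n$. So $V(f^n)\subset\operatorname{post}f$, and $\#V(f^n)\le(2d-2)n$. Part (a) follows by applying Theorem C to $f^n$.

For (b), a fixed point $p$ of $f^n$ has $\deg_{f^n}(p)>1$ only if its orbit contains a critical point. There are finitely many such periodic orbits. If one of them has period $k$ and is not totally invariant, then $\deg_{f^k}(p)\le d^k-1$ on it. Hence $\deg_{f^n}(p)\le(d^k-1)^{n/k}$ whenever $k$ divides $n$. So there are constants $C$ and $\lambda<d$ for which Theorem C gives
$$N_n(f)\ \ge\ d^n+1-(2d-2)n-C\lambda^n .$$

For (c), every point of a totally invariant periodic orbit has local degree $d$. By Riemann–Hurwitz, such an orbit has at most two points. In view of (b), only the case of a totally invariant 2-cycle remains. Its two points are then the only critical points and the only critical values of $f^n$. For odd $n$ they are not fixed by $f^n$, so Theorem C gives $N_n(f)\ge d^n-1$. ∎
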